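\documentclass[11pt,twoside,reqno]{amsart}

\usepackage{microtype}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[left=2.3cm,top=3cm,right=2.3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\OO}{\mathcal{S}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\past}{\mathcal{P}}
\newcommand{\iii}{\mathtt{i}}
\newcommand{\jjj}{\mathtt{j}}
\newcommand{\kkk}{\mathtt{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fii}{\varphi}
\newcommand{\la}{\langle}
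\newcommand{\ra}{\rangle}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Ergodic measures on self-conformal sets with arbitrary overlaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dimension of projections of ergodic measures onto attractors of M\"obius iterated function systems on $\R^d$. For $d \ge 3$, these are all the conformal systems. If the projection does not concentrate near spheres and the dual measure has positive dimension, then the dimension is $\min\{d,h/\chi\}$, where $h$ is the entropy rate of the composed maps and $\chi$ is the Lyapunov exponent. No separation, Diophantine, or independence assumption is made. For irreducible systems, we deduce the dimension drop conjecture for the attractor, for Gibbs measures, for all sub self-conformal sets of nearly maximal expected dimension, and for $L^q$-spectra with $q$ slightly larger than one.
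\end{abstract}

\maketitle

\section{Introduction}

A finite family of conformal contractions $\fii_1,\ldots,\fii_N$ of a domain in $\R^d$ determines a unique non-empty compact set $F$ with
\begin{equation*}
  F = \bigcup_{i=1}^N \fii_i(F).
\end{equation*}
If $d \ge 3$, then Liouville's theorem forces the maps to be M\"obius transformations. In lower dimensions, M\"obius systems are the basic non-linear examples, and they include continued fractions with restricted digits. Every ergodic measure $\nu$ on the space of addresses projects to a measure $\pi\nu$ on $F$. When the pieces $\fii_i(F)$ are separated, the dimension of $\pi\nu$ is the ratio $h/\chi$ of the entropy and the Lyapunov exponent. The largest of these ratios is the zero $P^{-1}(0)$ of the pressure, and it equals $\dimh(F)$.

Our concern is what survives of this when the pieces overlap. The dimension can fall below $\min\{d,h/\chi\}$ if two different words define the same map. The dimension drop conjecture predicts that, outside degenerate situations, such exact overlaps are the only cause. Angelevska, K\"aenm\"aki, and Troscheit \cite{AKT} confirmed it for self-conformal subsets of the line having positive Hausdorff measure, and they explained why the methods available for similarities are hard to carry over to non-linear maps.

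Most of the progress rests on the work of Hochman \cite{Hochman2014, HochmanRd} and assumes that distinct compositions of length $n$ stay exponentially far apart. Under this assumption, Bernoulli measures were treated for M\"obius maps of the line by Hochman and Solomyak \cite{HS} and Solomyak and Takahashi \cite{ST}, for analytic maps of the line by Rapaport \cite{Rapaport}, and in the plane by Rapaport and Ren \cite{RR} and Feng and Rapaport \cite{FR}. Jordan and Rapaport \cite{JR} reached all ergodic measures for exponentially separated similarities of the line by using the $L^q$ theorem of Shmerkin \cite{Shmerkin}. That theorem fails for non-linear maps, see Usuki \cite{Usuki}, and B\'ar\'any, Simon, and \'Spiewak \cite{BSS} single out the non-linear ergodic case as a problem even under exponential separation. Such separation does not follow from the absence of exact overlaps \cite{Baker, BK}. It was recently removed for Bernoulli measures and similarities of the line by OpenAI \cite{OpenAI} and by Kittle and Kogler \cite{KK}. Their proofs add independent copies of a random translation, and, as pointed out in \cite{KK}, they depend on the commutativity of addition.

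Our main result, Theorem \ref{thm:main}, removes both separation and independence for M\"obius systems in every dimension. It applies to each ergodic measure satisfying two non-degeneracy conditions, one on the point coded by the future of the address and one on the dual point coded by its past. By Proposition \ref{thm:open}, if the system is irreducible, then these conditions hold for all Gibbs measures and for all ergodic measures having small entropy relative to a given Gibbs measure. This yields the dimension drop conjecture for the attractor and its large invariant subsets in Theorem \ref{thm:sets}, and for $L^q$-spectra in Theorem \ref{thm:Lq}.

The proof has two parts. In Theorem \ref{thm:fine}, we show that if $\dim(\pi\nu)<d$, then a composition of length $n$ observed at any exponential precision carries no more entropy than the location of its image. This follows the scheme of \cite{Hochman2014, HochmanRd}. The additional work is to handle dependent letters and to exclude saturation along directions that may depend on the past. The second part replaces the separation hypothesis, and it does not use \cite{OpenAI, KK}. If the dimension drops, then we can couple two long words which define almost the same map, agree on every second block, and differ as maps on many of the other blocks. The discrepancy between the two words at an intermediate time can be computed from the earlier letters. Since it cancels in the end, it can also be computed from the later letters. A common block stretches the discrepancy and imprints its own dual point on it. The later letters therefore know this dual point, whereas an entropy count shows that they know almost nothing about the block.

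Section \ref{sec:ergodic} contains the definitions and the results on ergodic measures, and Section \ref{sec:drop} the applications to the dimension drop conjecture. The remaining proofs occupy Sections \ref{sec:fine}--\ref{sec:Lq}.

\section{Ergodic measures on self-conformal sets} \label{sec:ergodic}

Let $d \ge 1$. A \emph{M\"obius map} is a finite composition of reflections in spheres and hyperplanes of $\R^d \cup \{\infty\}$. From now on, a \emph{sphere} means a sphere of codimension one or a hyperplane. The differential of a M\"obius map $g$ is a similarity, whose ratio we denote by $|g'(x)|$, and
\begin{equation} \label{eq:mobius}
  |g(x)-g(y)|^2 = |g'(x)||g'(y)||x-y|^2.
\end{equation}
A family $\Phi = \{\fii_i\}_{i=1}^N$ of M\"obius maps is a \emph{M\"obius system} if there is a bounded open convex set $\Omega \subset \R^d$ such that $\overline{\fii_i(\Omega)} \subset \Omega$ and $\sup_{\Omega}|\fii_i'| < 1$ for all $i$. We choose the coordinates so that the attractor $F$ contains the origin.

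Let $\Sigma = \{1,\ldots,N\}^\Z$, let $\sigma$ be the left shift, and let $\Sigma_n$ be the set of words of length $n$. For $\iii = i_1\cdots i_n$, write $\fii_\iii = \fii_{i_1} \circ \cdots \circ \fii_{i_n}$ and $r_\iii = |\fii_\iii'(0)|$, and let $[\iii]$ be the corresponding cylinder. For $\omega \in \Sigma$, write $\omega_k^n = \omega_k \cdots \omega_n$ and $\pi(\omega) = \lim_{n\to\infty} \fii_{\omega_1^n}(0)$.

Let $\nu$ be an ergodic $\sigma$-invariant probability measure, and regard $\omega$ as a random sequence with law $\nu$. We denote Shannon entropy by $H$ and mutual information by $I$, and all logarithms are to base $2$. Define
\begin{equation*}
  h(\nu) = \lim_{n\to\infty} \tfrac1n H(\omega_1^n), \qquad
  h_\Phi(\nu) = \lim_{n\to\infty} \tfrac1n H(\fii_{\omega_1^n}), \qquad
  \chi(\nu) = -\lim_{n\to\infty} \tfrac1n \log r_{\omega_1^n}.
\end{equation*}
The first two limits exist by subadditivity. The third exists almost surely and in $L^1$ by the ergodic theorem. We say that $\Phi$ has an \emph{exact overlap} if $\fii_\iii = \fii_\jjj$ for some $\iii \ne \jjj$. If there is none, then $h_\Phi(\nu) = h(\nu)$. By Feng and Hu \cite[Theorem 2.8]{FH}, the measure $\pi\nu$ is exact dimensional: the ratio $\log \pi\nu(B(x,r))/\log r$ converges almost everywhere, as $r \downarrow 0$, to a constant $\dim(\pi\nu)$.

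The past of $\omega$ codes a second point. Let $\iota(x) = x/|x|^2$ and set
\begin{equation*}
  \theta_\iii = \iota(\fii_\iii^{-1}(\infty)), \qquad \theta(\omega) = \lim_{n\to\infty} \theta_{\omega_{-n}^0}.
\end{equation*}
The limit exists by Lemma \ref{thm:geometry}. We call $\theta\nu$ the \emph{dual measure}. It is the distribution of the pole of a long composition, seen in a bounded chart. In the line, the dual point encodes the limit geometry of Sullivan \cite{Sullivan}; see also the dual system of B\'ar\'any, Kolossv\'ary, and Troscheit \cite{BKT}.

We say that a probability measure $\mu$ \emph{avoids} a family of sets if for every $\eps>0$ there are $\kappa,r_0>0$ and a Borel set $E$ with $\mu(E)>1-\eps$ such that
\begin{equation*}
  \mu(\{x \in E : \dist(x,S) \le r\}) \le r^\kappa
\end{equation*}
for all $0<r<r_0$ and all $S$ in the family. The measure $\nu$ is \emph{non-degenerate} if
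\begin{enumerate}[(N1)]
  \item $\pi\nu$ avoids spheres,
  \item $\theta\nu$ avoids points.
\end{enumerate}
Condition (N1) is automatic if $\dim(\pi\nu)>d-1$. Condition (N2) holds whenever the lower local dimension of $\theta\nu$ is positive almost everywhere. The following theorem is our main result, and its proof is given in Section \ref{sec:main}.

\begin{theorem} \label{thm:main}
  Let $\Phi$ be a M\"obius system on $\R^d$ and $\nu$ a non-degenerate ergodic measure. Then
  \begin{equation*}
    \dim(\pi\nu) = \min\biggl\{ d, \frac{h_\Phi(\nu)}{\chi(\nu)} \biggr\}.
  \end{equation*}
\end{theorem}

\begin{remark}
  Example \ref{ex:fixed} shows that (N1) cannot be omitted. Condition (N2) is where non-linearity enters: it fails for every measure if the maps are similarities, so the theorem does not contain the results of \cite{JR, OpenAI, KK}. We do not know whether (N2) can be omitted. Nor do we treat the conformal maps in dimensions one and two that are not M\"obius.
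\end{remark}

To state the intermediate result, we represent M\"obius maps by matrices. Write $\hat x = (1,x,|x|^2) \in \R^{d+2}$, and let $B$ be the non-degenerate symmetric bilinear form on $\R^{d+2}$ with $B(\hat x,\hat y) = |x-y|^2$. By \eqref{eq:mobius}, the formula
\begin{equation*}
  [g]\hat x = |g'(x)|^{-1}\widehat{g(x)}
\end{equation*}
defines a matrix $[g]$ preserving $B$, and $g \mapsto [g]$ is a homomorphism. In any Euclidean space, let $\DD_s$ be the partition into dyadic cubes of side length $2^{-\lfloor s \rfloor}$, and let $\DD_s(x)$ be the cube containing $x$. The next theorem is proved in Section \ref{sec:fine}.

\begin{theorem} \label{thm:fine}
  Let $\Phi$ be a M\"obius system on $\R^d$ and $\nu$ a non-degenerate ergodic measure with $\dim(\pi\nu)<d$. Then, for every sufficiently large $A$,
  \begin{equation*}
    \lim_{n\to\infty} \tfrac1n H\bigl(\DD_{An}([\fii_{\omega_1^n}])\bigr) = \chi(\nu)\dim(\pi\nu).
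  \end{equation*}
\end{theorem}

We call $\Phi$ \emph{irreducible} if $F$ is not contained in a sphere and the maps $\fii_i$ have no common fixed point in $\R^d \cup \{\infty\}$. An invariant probability measure $m$ is \emph{quasi-Bernoulli} if it has full support and $m[\iii\jjj]/(m[\iii]m[\jjj])$ is bounded away from zero and infinity. Such measures are ergodic, and they include the Gibbs measures of H\"older potentials. The \emph{relative entropy} of an invariant measure $\nu$ is
\begin{equation*}
  h(\nu \,|\, m) = \lim_{n\to\infty} \frac1n \sum_{\iii \in \Sigma_n} \nu[\iii] \log\frac{\nu[\iii]}{m[\iii]} \ge 0.
\end{equation*}
The following proposition, proved in Section \ref{sec:open}, supplies many non-degenerate measures.

\begin{proposition} \label{thm:open}
  Let $\Phi$ be an irreducible M\"obius system and $m$ a quasi-Bernoulli measure. Then there is $\kappa>0$ such that every ergodic $\nu$ with $h(\nu \,|\, m)<\kappa$ is non-degenerate.
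\end{proposition}

\section{Dimension drop conjecture} \label{sec:drop}

Let $\Gamma \subset \Sigma$ be a non-empty compact invariant set, and let $\Gamma_n$ be the set of words of length $n$ occurring in it. The set $\pi(\Gamma)$ is called \emph{sub self-conformal}. Its expected dimension is the zero $s(\Gamma)$ of the pressure
\begin{equation*}
  P_\Gamma(s) = \lim_{n\to\infty} \tfrac1n \log \sum_{\iii \in \Gamma_n} r_\iii^s.
\end{equation*}
We write $P = P_\Sigma$ and let $\chi_{\max} < \infty$ be the supremum of the Lyapunov exponents. We use the standard facts on Gibbs measures and the variational principle from \cite{Bowen}.

\begin{theorem} \label{thm:sets}
  Let $\Phi$ be an irreducible M\"obius system on $\R^d$ with no exact overlaps. Then $\dim(\pi m) = \min\{d,h(m)/\chi(m)\}$ for every quasi-Bernoulli measure $m$. Furthermore, there is $s_0<P^{-1}(0)$ such that
  \begin{equation*}
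    \dimh(\pi(\Gamma)) = \min\{d,s(\Gamma)\}
  \end{equation*}
  whenever $s(\Gamma)>s_0$. In particular, $\dimh(F) = \min\{d,P^{-1}(0)\}$.
\end{theorem}

\begin{proof}
  The first claim follows from Theorem \ref{thm:main} and Proposition \ref{thm:open}. For the second, let $s = P^{-1}(0)$, and let $m$ be the Gibbs measure for which $m[\iii]$ is comparable to $r_\iii^s$. Take $\kappa$ from Proposition \ref{thm:open} and set $s_0 = s-\kappa/\chi_{\max}$. By the variational principle, $\Gamma$ supports an ergodic measure $\nu$ with $h(\nu) = s(\Gamma)\chi(\nu)$. If $s(\Gamma)>s_0$, then $h(\nu \,|\, m) = (s-s(\Gamma))\chi(\nu)<\kappa$. Theorem \ref{thm:main} now gives $\dimh(\pi(\Gamma)) \ge \dim(\pi\nu) = \min\{d,s(\Gamma)\}$. The opposite inequality is obtained by covering with cylinders.
\end{proof}

Let $m$ be the Bernoulli measure of a positive probability vector $(p_1,\ldots,p_N)$, and write $p_\iii = m[\iii]$. For $q>1$, the \emph{$L^q$-spectrum} of $\pi m$ and its expected value $T(q)$ are defined by
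\begin{equation*}
  \tau(q) = \liminf_{M\to\infty} -\frac1M \log \sum_{D \in \DD_M} \pi m(D)^q, \qquad
  \lim_{n\to\infty} \frac1n \log\sum_{\iii \in \Sigma_n} p_\iii^q r_\iii^{-T(q)} = 0.
\end{equation*}
The proof of the next theorem is in Section \ref{sec:Lq}.

\begin{theorem} \label{thm:Lq}
  Let $\Phi$ be an irreducible M\"obius system on $\R^d$ with no exact overlaps, and let $m$ be as above. Then there is $q_0>1$ such that $\tau(q) = \min\{d(q-1),T(q)\}$ for all $1<q \le q_0$.
\end{theorem}

Usuki \cite{Usuki} obtained this formula in the line under a Diophantine condition, and showed that it can fail for large $q$ even under that condition.

\section{Proof of Theorem \ref{thm:fine}} \label{sec:fine}

Let $X$ be the closure of $\bigcup_i \fii_i(\Omega)$. It is a compact subset of $\Omega$, it contains $F$ in its interior, and $\fii_i(X) \subset X$ for all $i$. Fix $0<\lambda_0<\lambda<1$ such that $\lambda_0 \le |\fii_i'| \le \lambda$ on $X$. The letter $C$ and the constants in $\approx$ and $O(\cdot)$ depend only on $\Phi$, unless indicated otherwise. For a polynomial $f$, write $\|f\| = \sup_X|f|$. On polynomials of bounded degree, this norm is comparable to the largest coefficient. The orthogonal projection onto a subspace $V$ is denoted by $\Pi_V$.

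Let $\Theta = \iota((\R^d \cup \{\infty\}) \setminus \Omega)$, which is a compact subset of $\R^d$. Define $\fii_\iii^* = \iota \circ \fii_\iii^{-1} \circ \iota$ and
\begin{equation*}
  \varrho_a(x) = 1-2\la a,x \ra+|a|^2|x|^2, \qquad \psi_a(x) = \iota(\iota(x)-a) = \frac{x-|x|^2a}{\varrho_a(x)}.
\end{equation*}
For two M\"obius maps $g$ and $\tilde g$, set
\begin{equation} \label{eq:D}
  D_{g,\tilde g}(x) = \frac{|g(x)-\tilde g(x)|^2}{|g'(x)||\tilde g'(x)|} = B([g]\hat x,[\tilde g]\hat x).
\end{equation}
The last expression shows that $D_{g,\tilde g}$ is a polynomial of degree at most four.

\begin{lemma} \label{thm:geometry}
  Let $\iii,\jjj \in \Sigma_n$, $a,b \in \Theta$, and $x \in X$.
  \begin{enumerate}
    \item We have $|\psi_a'(x)|^{-1} = \varrho_a(x) \approx 1$ and $\fii_\iii = \fii_\iii(0)+\fii_\iii'(0)\psi_{\theta_\iii}$. In particular, $|\fii_\iii'(x)| = r_\iii/\varrho_{\theta_\iii}(x) \approx r_\iii$.
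    \item We have $\fii_\iii^*(\Theta) \subset \Theta$, $|\fii_\iii^*(a)-\fii_\iii^*(b)| \approx r_\iii|a-b|$, and $\theta_{\kkk\iii} = \fii_\iii^*(\theta_\kkk)$ for every word $\kkk$.
    \item We have $\psi_a \circ \fii_\iii = S \circ \psi_{\fii_\iii^*(a)}$, where $S$ is a similarity with linear part $\psi_a'(\fii_\iii(0))\fii_\iii'(0)$.
    \item We have $\|[\fii_\iii]^{\pm1}\| \le 2^{Cn}$ and $\|[\fii_\iii]-[\fii_\jjj]\| \le 2^{Cn}\|D_{\fii_\iii,\fii_\jjj}\|^{1/2}$ for $n \ge 1$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The map $\psi_a$ fixes the origin, has the identity as its differential there, and has its pole at $\iota(a) \notin \Omega$. Two M\"obius maps with the same pole differ by a similarity. This gives (1) and (3). For (2), note that $\fii_\iii^{-1}$ preserves the complement of $\Omega$. With $z = \iota(a)$, the chain rule and \eqref{eq:mobius} give $|(\fii_\iii^*)'(a)| = r_\iii|z|^2/|z-\fii_\iii(0)|^2 \approx r_\iii$, and we apply \eqref{eq:mobius} once more.

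  For (4), fix $d+2$ points $y$ of $X$ for which the vectors $\hat y$ form a basis. Applying \eqref{eq:mobius} to three of them expresses $|\fii_\iii'(y)|$ as a monomial in the distances between their images, and these distances lie between $2^{-Cn}$ and $C$. Hence $[\fii_\iii]$ has norm at most $2^{Cn}$ and depends on the images in a $2^{Cn}$-Lipschitz manner. Finally, $|\fii_\iii-\fii_\jjj|^2 \le D_{\fii_\iii,\fii_\jjj}$ on $X$, and $[\fii_\iii]^{-1}$ is the adjoint of $[\fii_\iii]$ with respect to $B$.
\end{proof}

Since $F$ lies in the interior of $X$, it also follows that
\begin{equation} \label{eq:distance}
  \dist(\fii_\iii(y),S) \ge C^{-1}r_\iii\min\{1,\dist(y,\fii_\iii^{-1}(S))\}
\end{equation}
for all $y \in F$ and all sets $S$.

For the rest of this section, $\nu$ is ergodic and non-degenerate, and $\alpha = \dim(\pi\nu)<d$. We abbreviate $\theta = \theta(\omega)$ and $x_n = \fii_{\omega_1^n}(0)$, and we enlarge the probability space whenever necessary. Let $\past$ be the $\sigma$-algebra generated by $\omega_k$, $k \le 0$. Since $H(\omega_1^n \,|\, \past) = nh(\nu)$, we have
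\begin{equation} \label{eq:past}
  I(\omega_1^n;\past) = o(n).
\end{equation}
This is the only form of independence available to us, so we give it a name. An \emph{observer} of $\omega_1^n$ is a sequence of $\sigma$-algebras $\OO_n$, indexed by an infinite set of integers $n$, such that $I(\omega_1^n;\OO_n) = o(n)$. By stationarity, any other word of $n$ consecutive letters may be used in place of $\omega_1^n$. If $t$ and $n-t$ are both comparable to $n$, then $\OO_n$ is an observer of $\omega_1^t$. Moreover, by the chain rule and \eqref{eq:past}, $(\OO_n,\omega_1^t)$ is an observer of $\omega_{t+1}^n$.

\begin{lemma} \label{thm:observer}
  Let $\OO_n$ be an observer of $\omega_1^n$ and $\gamma>0$. If $E_n$, $a_n$, and $f_n$ are $\OO_n$-measurable, then the probability of each of the following events tends to zero:
  \begin{enumerate}
    \item $x_n \in E_n$, where $E_n$ is a union of at most $2^{(\alpha-\gamma)s}$ cubes of $\DD_s$ and $\gamma n \le s \le \chi n$,
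    \item $|\theta_{\omega_1^n}-a_n| \le 2^{-\gamma n}$, where $a_n$ is a point,
    \item $|f_n(x_n)| \le 2^{-\gamma n}$, where $f_n$ is a polynomial of bounded degree with $\|f_n\|=1$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  If $\mathcal{B} \subset \Sigma_n$ is an $\OO_n$-measurable set of words whose $\nu$-measure is always at most $2^{-u}$, then the data processing inequality gives
  \begin{equation} \label{eq:information}
    \PP(\omega_1^n \in \mathcal{B}) \le \frac{I(\omega_1^n;\OO_n)+1}{u}.
  \end{equation}
  By exact dimensionality and the ergodic theorem, there are sets $\WW_n \subset \Sigma_n$, of measure tending to one, with the following property: the words $\iii \in \WW_n$ with $\fii_\iii(0)$ in a given cube of $\DD_s$ have total measure at most $2^{-\alpha s+o(n)}$. Now (1) follows from \eqref{eq:information}.

  In (2) and (3), we may assume that $\gamma$ is small. Let $E$ and $\kappa$ be given by (N1) for some $\eps>0$. The words $\iii \in \Sigma_n$ with $\nu([\iii] \cap \pi^{-1}E) \ge \nu[\iii]/2$ have total measure at least $1-2\eps$. Those among them for which $\fii_\iii(0)$ is within $2^{-\gamma n}$ of a given sphere have measure $O(2^{-\kappa\gamma n})$. Therefore, by \eqref{eq:information},
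  \begin{equation} \label{eq:sphere}
    \PP(\dist(x_n,S_n) \le 2^{-\gamma n}) \to 0
  \end{equation}
  for all $\OO_n$-measurable spheres $S_n$. The same argument with (N2) proves (2), because $|\theta(\sigma^n\omega)-\theta_{\omega_1^n}| \le C\lambda^n$.

  We reduce (3) to \eqref{eq:sphere} by differentiating, in the manner of \cite{KLW}. Suppose that $|f_n(x_n)| \le 2^{-\gamma n}$ and $n$ is large. As $\|f_n\|=1$, there is a least $j \ge 1$ such that some derivative of order $j$ has absolute value larger than $2^{-10^{-j}\gamma n}$ at $x_n$. Hence, with $u = 10^{-j}\gamma n$, some derivative $f$ of $f_n$ of order $j-1$ satisfies
  \begin{equation*}
    |f(x_n)| \le 2^{-10u} \quad\text{and}\quad |\nabla f(x_n)| \ge 2^{-u}.
  \end{equation*}
  There are boundedly many derivatives, so we may fix one. Let $t = \lfloor 3u/\chi \rfloor$. With probability tending to one, $r_{\omega_1^t} = 2^{-3u+o(n)}$. Expanding $f$ at $x_t$, we then see that $x_n$ is within $2^{-5u+o(n)}$ of the hyperplane $\{x : f(x_t)+\la \nabla f(x_t),x-x_t \ra = 0\}$. By \eqref{eq:distance}, the point $\fii_{\omega_{t+1}^n}(0)$ is within $2^{-u}$ of a sphere determined by $(\OO_n,\omega_1^t)$. This has vanishing probability by \eqref{eq:sphere}.
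\end{proof}

We repeatedly use the following form of Markov's inequality. If a distribution has entropy at most $(b-\gamma)s$, then some set of at most $2^{bs}$ of its atoms carries mass at least $\gamma/b$. Write $H^A$ for entropy computed under $\PP(\,\cdot\,|\,A)$. Lemma \ref{thm:observer}(1) thus implies
\begin{equation} \label{eq:lower}
  H^{A_n}(\DD_s(x_n) \,|\, \OO_n) \ge \alpha s-o(n)
\end{equation}
whenever $s \le \chi n$ and the events $A_n$ have probabilities bounded away from zero.

The inverse theorem for entropy is obstructed by measures that are spread along parallel lines. The next lemma excludes them. A \emph{$(k,r)$-plate} is the $r$-neighbourhood of an affine $k$-plane.

\begin{lemma} \label{thm:tubes}
  There is $c>0$ with the following property. If $E_n$ is a $\past$-measurable union of at most $2^{(\alpha-1+2c)\chi n}$ parallel $(1,2^{-\chi n})$-plates, then $\PP(\psi_\theta(x_n) \in E_n) \to 0$.
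\end{lemma}

\begin{proof}
  Let $T(k,c)$ be the following statement: there are an observer $\OO_n$, with respect to which $\theta$ is measurable, and $\OO_n$-measurable unions $E_n$ of at most $2^{(\alpha-k+c)\chi n}$ parallel $(k,2^{-\chi n})$-plates, such that $\PP(\psi_\theta(x_n) \in E_n)$ is bounded away from zero. If $c<d-\alpha$, then $T(d,c)$ is false, since $E_n$ must be empty. It therefore suffices to prove that $T(k,c)$ implies $T(k+1,5c)$ for $1 \le k<d$.

  Assume $T(k,c)$, drop the index $n$, and let $V$ be the direction of the plates. Let $(\tilde\theta,\tilde V,\tilde E)$ be a copy of $(\theta,V,E)$ which has the same conditional law given $\omega_1^n$ and is conditionally independent of everything else. The two triples generate an observer $\OO$, as mutual information is subadditive under conditional independence. By the Cauchy--Schwarz inequality, the event
  \begin{equation*}
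    A = \{\psi_\theta(x_n) \in E \text{ and } \psi_{\tilde\theta}(x_n) \in \tilde E\}
  \end{equation*}
  has probability bounded away from zero. Put $s = \chi n/2$, $t = \lfloor n/2 \rfloor$, $\OO' = (\OO,\omega_1^t)$, and
  \begin{equation*}
    z = \psi_{\theta(\sigma^t\omega)}(\fii_{\omega_{t+1}^n}(0)).
  \end{equation*}
  By Lemma \ref{thm:geometry}, $\psi_\theta(x_n) = S_1(z)$ and $\psi_{\tilde\theta}(x_n) = S_2(z+O(r_{\omega_1^t}))$, where $S_1$ and $S_2$ are $\OO'$-measurable similarities of ratio $\approx r_{\omega_1^t}$. Recall that $\log r_{\omega_1^t} = -s+o(n)$ in $L^1$. Let $V_1$ and $V_2$ be the preimages of $V$ and $\tilde V$ under the linear parts of $S_1$ and $S_2$.

  Consider $Y = \Pi_{V^\perp}\psi_\theta(x_n)$. The definition of $A$ gives $H^A(\DD_{2s}(Y) \,|\, \OO) \le 2(\alpha-k+c)s+O(1)$, and \eqref{eq:lower} gives $H^A(\DD_s(Y) \,|\, \OO) \ge (\alpha-k)s-o(n)$. Since $H^A(\DD_s(Y) \,|\, \OO') = o(n)$, subtraction yields $H^A(\DD_{2s}(Y) \,|\, \OO') \le (\alpha-k+2c)s+o(n)$. The same applies to the copy. After rescaling,
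  \begin{equation} \label{eq:two}
    H^A(\DD_s(\Pi_{V_i^\perp}z) \,|\, \OO') \le (\alpha-k+2c)s+o(n), \qquad i \in \{1,2\}.
  \end{equation}

  We next show that $V_1$ and $V_2$ are not too close. Let $G(x)$ be the difference of the orthogonal projections onto $\psi_\theta'(x)^{-1}V$ and $\psi_{\tilde\theta}'(x)^{-1}\tilde V$. By Lemma \ref{thm:geometry}(3), $\|\Pi_{V_1}-\Pi_{V_2}\| = \|G(x_t)\|$. The entries of $\varrho_\theta^2\varrho_{\tilde\theta}^2G$ are polynomials of bounded degree. Writing $x \wedge a = xa^\top-ax^\top$, the orthogonal part of $\psi_a'(x)$ is $\mathrm{Id}+2x \wedge a+O(|x|^2)$. Thus $G(0) = \Pi_V-\Pi_{\tilde V}$, and the derivative of $G$ at the origin in a unit direction $e$ is
  \begin{equation*}
    2\bigl((e \wedge a)\Pi_V-\Pi_V(e \wedge a)\bigr)+O(\|G(0)\|), \qquad a = \tilde\theta-\theta.
  \end{equation*}
  The commutator has norm at least $|\Pi_Va|$ if $e \in V^\perp$, and at least $|\Pi_{V^\perp}a|$ if $e \in V$. Both choices are available since $0<k<d$. Hence one of the polynomials has norm at least $C^{-1}|\theta-\tilde\theta|$. Now $I(\omega_{1-n}^0;\tilde\theta) \le I(\omega_{1-n}^0;\omega_1^n) = o(n)$, so $\tilde\theta$ is an observer of $\omega_{1-n}^0$. Parts (2) and (3) of Lemma \ref{thm:observer} show in turn that, with probability tending to one, $|\theta-\tilde\theta| \ge 2^{-o(n)}$ and $\|G(x_t)\| \ge 2^{-o(n)}$.

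  We may thus choose an $\OO'$-measurable unit vector $e \in V_2$ with $\dist(e,V_1) \ge 2^{-o(n)}$, outside an event of vanishing probability. Let $W$ be a $(k+1)$-dimensional subspace containing $V_1$ and $e$. By \eqref{eq:two},
  \begin{equation*}
    H^A(\DD_s(\Pi_{e^\perp}z) \,|\, \OO') \le (\alpha-1+2c)s+o(n).
  \end{equation*}
  Each of $\Pi_{V_1^\perp}z$ and $\Pi_{e^\perp}z$ determines $\Pi_{W^\perp}z$. Known to precision $2^{-s}$, together they determine $z$ to precision $2^{-s+o(n)}$. Submodularity of entropy and \eqref{eq:lower}, applied to $\omega_{t+1}^n$, give
  \begin{equation*}
    H^A(\DD_s(\Pi_{W^\perp}z) \,|\, \OO') \le (\alpha-k+2c)s+(\alpha-1+2c)s-\alpha s+o(n) = (\alpha-k-1+4c)s+o(n).
  \end{equation*}
  By Markov's inequality, $T(k+1,5c)$ holds for the sequence $\sigma^t\omega$, the length $n-t$, and the observer $\OO'$.
\end{proof}

Let $\eta_0$ be the conditional law of $\psi_\theta(\pi(\omega))$ given $\past$, and let $\eta_t$ be the same random measure for $\sigma^t\omega$. By exact dimensionality and \eqref{eq:past},
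\begin{equation} \label{eq:eta}
  \E H(\eta_0,\DD_M) = \alpha M+o(M).
\end{equation}
For a measure $\eta$, let $\eta^{x,s}$ be its normalised restriction to $\DD_s(x)$, rescaled to the unit cube. We use the inverse theorem of Hochman \cite[Theorem 2.8]{HochmanRd}, which reads as follows. For all $R,\eps'>0$ and $l \in \N$ there is $\delta_0>0$ such that the following holds for large $M$. Suppose that $\zeta$ and $\eta$ are probability measures on $[-R,R]^d$ with $H(\zeta*\eta,\DD_M)<H(\eta,\DD_M)+\delta_0M$. Then there are subspaces $V_0,\ldots,V_M$ such that, if $s$ is uniform in $\{0,\ldots,M\}$ and $x$ and $y$ have laws $\eta$ and $\zeta$, then with probability at least $1-\eps'$
\begin{equation} \label{eq:saturated}
  H(\eta^{x,s},\DD_l) \ge H(\Pi_{V_s^\perp}\eta^{x,s},\DD_l)+(\dim V_s-\eps')l
\end{equation}
and $\zeta^{y,s}$ gives mass at least $1-\eps'$ to the $\eps'$-neighbourhood of a translate of $V_s$.

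\begin{lemma} \label{thm:growth}
  For all $R,\eps>0$ there is $\delta>0$ such that
  \begin{equation*}
    \E H(\zeta*\eta_0,\DD_M) \ge \alpha M+\delta\bigl(\E H(\zeta,\DD_M)-\eps M\bigr)-o(M)
  \end{equation*}
  uniformly over all random probability measures $\zeta$ on $[-R,R]^d$, which may depend on $\eta_0$.
\end{lemma}

\begin{proof}
  We may assume that $R$ is large enough for $\eta_0$ to be supported on $[-R,R]^d$. Let $0<c<1$ be as in Lemma \ref{thm:tubes}. Call a measure $\xi$ on the unit cube \emph{flat} if
  \begin{equation*}
    H(\xi,\DD_l) \ge H(\Pi_{e^\perp}\xi,\DD_l)+(1-c/4)l
  \end{equation*}
  for some unit vector $e$. Let $s$ be uniform in $\{0,\ldots,M\}$ and let $x$ have law $\eta_0$. We first show that, if $l$ is large and then $M$ is large, the probability that $\eta_0^{x,s}$ is flat is as small as we wish.

  Fix $\gamma>0$. Call a set \emph{small} if it is a union of at most $2^{(\alpha-\gamma)l}$ cubes of $\DD_l$, or of at most $2^{(\alpha-1+c)l}$ parallel $(1,2^{-l})$-plates. Let $u_l(\eta)$ be the supremum of $\eta(E)$ over small sets $E$. For $n = \lceil l/\chi \rceil$, we have $|\pi(\omega)-x_n| \le 2^{-l+o(l)}$ with probability tending to one. Lemmas \ref{thm:observer}(1) and \ref{thm:tubes} therefore give $\E u_l(\eta_0) \to 0$ as $l \to \infty$.

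  Let $t(s)$ be the least $t$ with $r_{\omega_1^t} \le 2^{-s}$. By Lemma \ref{thm:geometry}(3), $\eta_0$ is the conditional expectation, given $\past$, of an image of $\eta_{t(s)}$ under a similarity of ratio $\approx 2^{-s}$. Each such image meets boundedly many cubes of $\DD_s$. Also, $t(s) \le C(s+1)$, and each $t$ equals $t(s)$ for at most $C$ values of $s$. Consequently,
  \begin{equation*}
    \E u_l(\eta_0^{x,s}) \le \frac{C}{M+1}\sum_{t \le C(M+1)} \E u_l(\eta_t) \le C'\,\E u_l(\eta_0).
  \end{equation*}
  By Markov's inequality, it follows that, with probability tending to one as $l \to \infty$ uniformly in $M$,
  \begin{equation*}
    H(\eta_0^{x,s},\DD_l) \ge (\alpha-2\gamma)l \quad\text{and}\quad \inf_e H(\Pi_{e^\perp}\eta_0^{x,s},\DD_l) > (\alpha-1+c/2)l.
  \end{equation*}
  On the other hand, the mean of $H(\eta_0^{x,s},\DD_l)$ tends to $\alpha l$ as $M \to \infty$, by telescoping and \eqref{eq:eta}. Hence $H(\eta_0^{x,s},\DD_l) \le (\alpha+c/4)l$ outside an event of probability $O(\gamma/c)+o(1)$. These bounds exclude flatness, and $\gamma$ was arbitrary.

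  Fix a large $l$ for which the probability of flatness is at most $\eps/(4d)$ for all large $M$. Let $f$ be $M+1$ times the conditional probability of flatness given $\eta_0$. Apply the inverse theorem with a small $\eps'$, and suppose that $H(\zeta*\eta_0,\DD_M)<H(\eta_0,\DD_M)+\delta_0M$. If $V_s \ne \{0\}$, then \eqref{eq:saturated} implies flatness: take $e \in V_s$. So $V_s \ne \{0\}$ for at most $f+\eps'(M+1)$ values of $s$. If $V_s = \{0\}$, then the concentration property gives $H(\zeta^{y,s},\DD_{l'}) \le d\eps'l'+O(1)$ for $l' = \lfloor \log(1/\eps') \rfloor$. Telescoping over $s$, we get $H(\zeta,\DD_M) \le df+\eps M/2$, provided that $\eps'$ is small and $M$ is large. Convolution decreases entropy by at most $O(1)$. Therefore, whether or not our supposition holds,
  \begin{equation*}
    H(\zeta*\eta_0,\DD_M)-H(\eta_0,\DD_M) \ge \frac{\delta_0}{2d}\bigl(H(\zeta,\DD_M)-df-\eps M/2\bigr)-O(1).
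  \end{equation*}
  Taking expectations and using \eqref{eq:eta} completes the proof.
\end{proof}

To record the size and the location of a cylinder, define
\begin{equation*}
  \ell(\iii) = \lceil -\log r_\iii \rceil, \qquad Q(\iii) = \bigl(\ell(\iii),\DD_{\ell(\iii)}(\fii_\iii(0))\bigr), \qquad Q_n = Q(\omega_1^n).
\end{equation*}
By Lemma \ref{thm:geometry}, $Q(\iii\jjj)$ is determined by $\iii$ and $Q(\jjj)$ up to boundedly many possibilities. Furthermore, uniformly in $k$,
\begin{equation} \label{eq:Q}
  H(Q_n) = \alpha\chi n+o(n), \qquad H(Q_k \,|\, Q_{k+n}) = O(\log n), \qquad H(Q_{k+n} \,|\, Q_k) = O(n).
\end{equation}
The first claim follows from exact dimensionality and $\E|\ell(\omega_1^n)-\chi n| = o(n)$, and the other two by counting. These facts hold for every ergodic measure.

The next proposition says that, if the early letters visibly influence much finer scales, then there is more entropy than the dimension allows.

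\begin{proposition} \label{thm:noise}
  For every $\eps>0$ there is $\delta>0$ such that, uniformly in $k \ge 0$,
  \begin{equation*}
    H(Q_{k+n} \,|\, Q_k) \ge \alpha\chi n+\delta\bigl(H(Q_{k+n} \,|\, Q_k,\omega_{k+1}^{k+n})-\eps n\bigr)-o(n).
  \end{equation*}
\end{proposition}

\begin{proof}
  Shift time so that the first $k$ letters form the word $\kkk = \omega_{1-k}^0$, and write $R_j = Q(\kkk\omega_1^j)$. Fix a large integer $m$, and let $M = \lceil \chi m \rceil$ and $p = \lfloor n/m \rfloor$. The functions $2^{\ell(\kkk)}\fii_\kkk'$ form a precompact family of matrix valued functions on $X$. Partition it into finitely many classes of diameter at most $2^{-M}$, and let $K$ be the class of the random word $\kkk$. For $0 \le i<p$, set
  \begin{equation*}
    \CC_i = (K,R_0,R_m,\ldots,R_{im},\omega_1^{im}), \qquad a_i = H(R_{(i+1)m} \,|\, \CC_i), \qquad b_i = H(R_{(i+1)m} \,|\, \CC_i,\omega_{im+1}^{(i+1)m}).
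  \end{equation*}
  The chain rule and \eqref{eq:Q} give
  \begin{equation} \label{eq:ab}
    H(R_n \,|\, R_0) \ge \sum_{i<p} a_i-O(p\log m), \qquad H(R_n \,|\, R_0,\omega_1^n) \le \sum_{i<p} b_i+O_m(1).
  \end{equation}

  Fix $i$, and write $j = im$, $\jjj = \omega_1^j$, $\ell = \ell(\kkk\jjj)$, and $y = \pi(\sigma^j\omega)$. The vector $2^\ell\fii_{\kkk\jjj}(0)$ is the sum of a $\CC_i$-measurable integer vector $v$ and a vector $\xi \in [0,1)^d$. By the chain rule and the choice of $K$, the matrix $2^\ell\fii_{\kkk\jjj}'(0)$ is within $O(2^{-M})$ of a $\CC_i$-measurable linear similarity $\Lambda$ of ratio $\approx 1$. If $j$ is large in terms of $m$, then Lemma \ref{thm:geometry} gives
  \begin{equation*}
    2^\ell\fii_{\kkk\jjj}(y) = v+\xi+\Lambda\psi_{\theta_\jjj}(y)+O(2^{-M}).
  \end{equation*}
  We have $\E|\ell(\kkk\omega_1^{j+m})-\ell-M| = o(m)$. So, given $\CC_i$, each of $R_{j+m}$ and $\DD_{\ell+M}(\fii_{\kkk\jjj}(y))$ determines the other up to entropy $o(m)$. Also, $\omega_{j+1}^{j+m}$ determines $\DD_M(y)$ up to entropy $o(m)$. Letting $\zeta$ be the conditional law of $\xi$ given $\CC_i$, we obtain
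  \begin{equation} \label{eq:ab2}
    a_i = H(\DD_M(\xi+\Lambda\psi_{\theta_\jjj}(y)) \,|\, \CC_i)+o(m), \qquad b_i \le \E H(\zeta,\DD_M)+o(m).
  \end{equation}

  Let $\mu$ be the conditional law of $y$ given $\jjj$, and $\mu'$ its conditional law given all letters up to time $j$. By martingale convergence, the expected total variation distance between $\mu$ and $\mu'$ on the finite partition induced by $\DD_M$ tends to zero as $j \to \infty$. Both $\CC_i$ and $\xi$ depend only on the letters up to time $j$. Hence, for $j$ large in terms of $m$, the entropy in the formula for $a_i$ changes by $O(1)$ if we replace $y$ by a point of law $\mu$ that is conditionally independent of these letters given $\jjj$. It then equals $\E H(\zeta*\Lambda\psi_{\theta_\jjj}\mu,\DD_M)$. For the same reason, and since $|\theta_\jjj-\theta(\sigma^j\omega)| \le C\lambda^j$, we may next replace $\psi_{\theta_\jjj}\mu$ by $\eta_j$. Thus
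  \begin{equation*}
    a_i = \E H(\Lambda^{-1}\zeta*\eta_j,\DD_M)+o(m).
  \end{equation*}
  By Lemma \ref{thm:growth} and \eqref{eq:ab2}, there is $\delta>0$, independent of $m$, such that
  \begin{equation*}
    a_i \ge \alpha\chi m+\delta(b_i-\eps m)-o(m)
  \end{equation*}
  for all but $O_m(1)$ indices $i$. All the errors are uniform in $k$. We sum over $i$, use \eqref{eq:ab}, and let first $n$ and then $m$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fine}]
  Write $J_n = \DD_{An}([\fii_{\omega_1^n}])$. The vector $[\fii_\iii]\hat 0$ has $1/r_\iii$ and $\fii_\iii(0)/r_\iii$ among its coordinates. For large $A$, it follows that $H(Q_n \,|\, J_n) = O(1)$. By \eqref{eq:Q}, it remains to prove that
  \begin{equation} \label{eq:J}
    H(J_n \,|\, Q_n) = o(n).
  \end{equation}
  Fix an integer $R$ which is large in terms of $A$. By \eqref{eq:Q}, $H(Q_{Rn} \,|\, Q_n) = \alpha\chi(R-1)n+o(n)$. Since $\eps$ is arbitrary in Proposition \ref{thm:noise}, we get
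  \begin{equation} \label{eq:future}
    H(Q_{Rn} \,|\, Q_n,\omega_{n+1}^{Rn}) = o(n).
  \end{equation}

  Let $k$ be the dimension of the space of polynomials of degree at most four. Let $U = (U_1,\ldots,U_k)$ consist of copies of $\omega_{n+1}^{Rn}$ that are conditionally independent given $\omega_1^n$, and put $z_i = \fii_{U_i}(0)$. By \eqref{eq:past}, $I(\omega_1^n;U) = o(n)$, and $(U_1,\ldots,U_{i-1})$ is an observer of $U_i$. Apply Lemma \ref{thm:observer}(3) to a polynomial of norm one vanishing at $z_1,\ldots,z_{i-1}$. It shows that, with probability tending to one, the evaluation functional at $z_i$ is at distance at least $2^{-o(n)}$ from the span of the previous ones. The determinant of the $k$ functionals is then at least $2^{-o(n)}$ in absolute value. Hence, with probability tending to one,
  \begin{equation} \label{eq:interpolation}
    \|f\| \le 2^n\max_i|f(z_i)|
  \end{equation}
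  for all polynomials $f$ of degree at most four.

  Suppose that \eqref{eq:interpolation} holds and that $\iii,\jjj \in \Sigma_n$ satisfy $Q(\iii U_i) = Q(\jjj U_i)$ for all $i$. Then $|\fii_\iii(z_i)-\fii_\jjj(z_i)| \le C\lambda^{Rn}$. Applying \eqref{eq:interpolation} to $D_{\fii_\iii,\fii_\jjj}$ and using Lemma \ref{thm:geometry}(4), we get $\|[\fii_\iii]-[\fii_\jjj]\| \le 2^{Cn}\lambda^{Rn} \le 2^{-An}$. Thus $U$ and the variables $Q(\omega_1^nU_i)$ determine $J_n$ up to entropy $o(n)$. By \eqref{eq:future}, $H(J_n \,|\, Q_n,U) = o(n)$. Since $I(J_n;U \,|\, Q_n) \le I(\omega_1^n;U) = o(n)$, we have proved \eqref{eq:J}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}} \label{sec:main}

Write $\alpha = \dim(\pi\nu)$. Since $Q(\iii)$ is a function of $\fii_\iii$, it follows from \eqref{eq:Q} that $\alpha\chi \le h_\Phi$. Suppose, for a contradiction, that
\begin{equation*}
  \alpha<d \quad\text{and}\quad \alpha\chi<h_\Phi,
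\end{equation*}
and put $c = (h_\Phi-\alpha\chi)/(2\log N)$. Fix a large constant $A$, depending only on $\Phi$, to be specified below. We consider words of length $L = 2pn$, where $n$ is large and $p$ is large in terms of $n$. An error $p \cdot o(n)$ denotes a quantity whose absolute value, divided by $pn$, tends to zero when first $p \to \infty$ and then $n \to \infty$.

Split $\omega_1^L$ into blocks $W_1,\ldots,W_{2p}$ of length $n$. Let $Z_j = Q(W_j)$ for odd $j$ and $Z_j = W_j$ for even $j$, and define
\begin{equation*}
  \CC = \bigl(J_L,(Q_{jn})_{j \le 2p},(Z_j)_{j \le 2p}\bigr).
\end{equation*}
Let $\tilde\omega_1^L = \tilde W_1 \cdots \tilde W_{2p}$ be a copy of $\omega_1^L$ that is conditionally independent of it given $\CC$. Conditionally independent copies play a similar role in the entropy version of the Balog--Szemer\'edi--Gowers lemma \cite{Tao}. The two words have the same value of $\CC$, and in particular the same even blocks. Write $Y_j = (W_j,\tilde W_j)$.

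The first lemma says that the pairs $Y_j$ are almost independent and often non-trivial.

\begin{lemma} \label{thm:coupling}
  We have
  \begin{equation*}
    \sum_j I(Y_j;(Y_i)_{i<j}) = \sum_j I(Y_j;(Y_i)_{i>j}) = p \cdot o(n)
  \end{equation*}
  and, if $n$ and $p$ are large, $\sum_{j \text{ odd}} \PP(\fii_{W_j} \ne \fii_{\tilde W_j}) \ge cp$.
\end{lemma}

\begin{proof}
  By \eqref{eq:Q}, $\sum_j H(Q_{jn} \,|\, Q_{(j-1)n}) = \alpha\chi L+p \cdot o(n)$. Summing the inequality of Proposition \ref{thm:noise} therefore gives
  \begin{equation*}
    \sum_j H(Q_{jn} \,|\, Q_{(j-1)n},W_j) = p \cdot o(n).
  \end{equation*}
  Here $W_j$ may be replaced by $Z_j$. Indeed, with $\kkk = \omega_1^{(j-1)n}$, the cost of doing so is
  \begin{equation*}
    I(Q_{jn};W_j \,|\, Q_{(j-1)n},Z_j) \le I(\kkk;W_j)+H(Q_{jn} \,|\, \kkk,Z_j) = o(n)+O(1).
  \end{equation*}
  Together with \eqref{eq:J} and the chain rule, this yields $H(\CC) \le \sum_j H(Z_j)+p \cdot o(n)$.

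  Put $H_j = 2H(W_j)-H(Z_j)$. Since $W_j$ and $\tilde W_j$ have the same law and the same value of $Z_j$, we have $H(Y_j) \le H_j$. Conversely, conditional independence gives
  \begin{equation*}
    H(Y_1,\ldots,Y_{2p}) = 2H(\omega_1^L)-H(\CC) \ge 2Lh(\nu)-H(\CC) \ge \sum_j H_j-p \cdot o(n).
  \end{equation*}
  Hence both $\sum_j H(Y_j)-H(Y_1,\ldots,Y_{2p})$ and $\sum_j(H_j-H(Y_j))$ are $p \cdot o(n)$. The former equals each of the two sums of mutual informations in the claim, by the chain rule.

  For odd $j$, write $c_j = \PP(\fii_{W_j} \ne \fii_{\tilde W_j})$. Fano's inequality gives
  \begin{equation*}
    H(Y_j)-H(W_j) = H(\tilde W_j \,|\, W_j) \le 1+c_jn\log N+H(W_j)-H(\fii_{W_j}).
  \end{equation*}
  Since $H(\fii_{W_j})-H(Z_j) = (h_\Phi-\alpha\chi)n+o(n)$, we get $c_jn\log N \ge 2cn\log N-o(n)-(H_j-H(Y_j))$. Summing over odd $j$ finishes the proof.
\end{proof}

Write $g_j = \fii_{W_1 \cdots W_j}$ and $\tilde g_j = \fii_{\tilde W_1 \cdots \tilde W_j}$. We measure the discrepancy between the two words after $j$ blocks by the polynomial $D_j = D_{g_j,\tilde g_j}$ of \eqref{eq:D}. It is a function of $(Y_i)_{i \le j}$. If $j$ is even, then $W_j = \tilde W_j$, and so
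\begin{equation} \label{eq:stretch}
  D_j(x) = \frac{D_{j-1}(\fii_{W_j}(x))}{|\fii_{W_j}'(x)|^2}.
\end{equation}
The second lemma says that $D_j$ is almost a function of the later blocks as well, and that it is often bounded from below independently of $p$.

\begin{lemma} \label{thm:discrepancy}
  For each $j<2p$ there is a polynomial $D_j^*$ of degree at most four, determined by $(Y_i)_{i>j}$, such that $\|D_j-D_j^*\| \le 2^{-L}$. Furthermore, there is $\Delta>0$, depending on $n$ but not on $p$, such that
  \begin{equation*}
    \sum_{j \text{ even}} \PP(\|D_{j-1}\| \ge \Delta) \ge cp/2.
  \end{equation*}
\end{lemma}

\begin{proof}
  Let $\iii = W_{j+1} \cdots W_{2p}$ and $\jjj = \tilde W_{j+1} \cdots \tilde W_{2p}$. As $[g_j]$ preserves $B$, we have $D_j(x) = B(\hat x,[g_j]^{-1}[\tilde g_j]\hat x)$, where
  \begin{equation*}
    [g_j]^{-1}[\tilde g_j] = [\fii_\iii][g_{2p}]^{-1}[\tilde g_{2p}][\fii_\jjj]^{-1}.
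  \end{equation*}
  The two words share $J_L$, so $\|[g_{2p}]-[\tilde g_{2p}]\| \le C2^{-AL}$. Set $D_j^*(x) = B(\hat x,[\fii_\iii][\fii_\jjj]^{-1}\hat x)$. By Lemma \ref{thm:geometry}(4), $\|D_j-D_j^*\| \le 2^{(C-A)L}$, and we choose $A \ge C+1$.

  Since the two words share $Q_{jn}$, we have $|g_j'| \approx |\tilde g_j'| \approx |g_j'(0)|$ on $X$. Therefore $\|D_j\|^{1/2} \approx \sup_X|g_j-\tilde g_j|/|g_j'(0)|$. Let $\Delta_0>0$ be the least of the numbers $\sup_X|\fii_\iii-\fii_\jjj|$ over $\iii,\jjj \in \Sigma_n$ with $\fii_\iii \ne \fii_\jjj$. Suppose that $j$ is odd and $\fii_{W_j} \ne \fii_{\tilde W_j}$. The identity
  \begin{equation*}
    g_{j-1} \circ \fii_{W_j}-g_{j-1} \circ \fii_{\tilde W_j} = (g_j-\tilde g_j)-(g_{j-1}-\tilde g_{j-1}) \circ \fii_{\tilde W_j}
  \end{equation*}
  shows that $\max\{\|D_j\|,\|D_{j-1}\|\} \ge C^{-1}\Delta_0^2$. Now $D_0 = 0$, and \eqref{eq:stretch} gives $\|D_{j-2}\| \ge \lambda_0^{2n}\|D_{j-1}\|$ if $j>1$. Thus $\|D_j\|$ or $\|D_{j-2}\|$ is at least $\Delta = C^{-1}\lambda_0^{2n}\Delta_0^2$. Each odd index is used at most twice in this way, and the claim follows from Lemma \ref{thm:coupling}.
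\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  For each large $n$, choose $p$ so large that the two lemmas apply and $2^{-L} \le \lambda^n\Delta$. By Markov's inequality, there is an even index $j<2p$ such that
  \begin{equation*}
    \PP(\|D_{j-1}\| \ge \Delta) \ge c/4, \qquad I(W_j;(Y_i)_{i<j}) = o(n), \qquad I(W_j;(Y_i)_{i>j}) = o(n).
  \end{equation*}
  Write $W = W_j$. As $n \to \infty$, both the earlier blocks and the later blocks are observers of $W$.

  The polynomial $D_{j-1}$ is determined by the earlier blocks. By Lemma \ref{thm:observer}(3), the event
  \begin{equation} \label{eq:good}
    \|D_{j-1}\| \ge \Delta \quad\text{and}\quad D_{j-1}(\fii_W(0)) \ge \lambda^{n/2}\|D_{j-1}\|
  \end{equation}
  has probability at least $c/4-o(1)$. Assume that it occurs. The set $\fii_W(X)$ has diameter $O(\lambda^n)$, so
  \begin{equation*}
    D_{j-1}(\fii_W(x)) = D_{j-1}(\fii_W(0))(1+O(\lambda^{n/2}))
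  \end{equation*}
  for all $x \in X$. Put $b = D_{j-1}(\fii_W(0))/r_W^2 \ge \lambda^{n/2}\Delta$. By \eqref{eq:stretch}, Lemma \ref{thm:geometry}(1), and Lemma \ref{thm:discrepancy},
  \begin{equation*}
    \|b^{-1}D_j^*-\varrho_{\theta_W}^2\| = O(\lambda^{n/2}).
  \end{equation*}
  The polynomial $\varrho_a^2$ has value $1$ and gradient $-4a$ at the origin. Consequently,
  \begin{equation*}
    \theta_W = -\frac{\nabla D_j^*(0)}{4D_j^*(0)}+O(\lambda^{n/2})
  \end{equation*}
  on the event \eqref{eq:good}. The quotient is determined by the later blocks. By Lemma \ref{thm:observer}(2), the probability of such an approximation tends to zero. This contradiction proves the theorem.
\end{proof}

\section{Proof of Proposition \ref{thm:open}} \label{sec:open}

Limits of spheres are spheres, points, or empty, and $F$ is contained in none of these. By compactness, there are $\gamma>0$ and $l \in \N$ such that for every sphere $S$ some $\jjj \in \Sigma_l$ satisfies $\dist(\fii_\jjj(F),S) \ge \gamma$. Apply this to $\fii_\iii^{-1}(S)$ and use \eqref{eq:distance}. We obtain $\gamma'>0$ such that, for every sphere $S$ and every word $\iii$ of length at most $n$, there is $\jjj \in \Sigma_l$ with
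\begin{equation*}
  \dist(\fii_{\iii\jjj}(F),S)>\gamma'\lambda_0^n.
\end{equation*}
As $m$ is quasi-Bernoulli, $m[\iii\jjj]/m[\iii]$ is bounded from below for $\jjj \in \Sigma_l$. So, at each of $\lfloor n/l \rfloor$ successive steps, a fixed proportion of the remaining mass leaves the $\gamma'\lambda_0^n$-neighbourhood of $S$. Hence there is $\kappa>0$ such that
\begin{equation} \label{eq:decay}
  \sum \{m[\iii] : \iii \in \Sigma_n \text{ and } \dist(\fii_\iii(F),S) \le \gamma'\lambda_0^n\} \le 2^{-2\kappa n}
\end{equation}
for all spheres $S$ and all large $n$.

By Lemma \ref{thm:geometry}(2), each $\fii_i^*$ has a unique fixed point in $\Theta$. These points are not all equal, since the maps $\fii_i$ have no common fixed point. Taking powers, we find words $\jjj$ and $\kkk$ of the same length for which $\fii_\jjj^*(\Theta)$ and $\fii_\kkk^*(\Theta)$ are disjoint. After decreasing $\gamma'$, a ball of radius $\gamma'\lambda_0^n$ misses $\fii_{\jjj\iii}^*(\Theta)$ or $\fii_{\kkk\iii}^*(\Theta)$ whenever $\iii$ has length at most $n$. The argument above, with words now extended to the left, gives \eqref{eq:decay} with $\fii_\iii^*(\Theta)$ in place of $\fii_\iii(F)$ and a point in place of $S$, possibly with a smaller $\kappa$.

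Suppose that $\nu$ is ergodic and $h(\nu \,|\, m)<\kappa$. By the Shannon--McMillan--Breiman theorem and the subadditive ergodic theorem, almost every $\omega$ satisfies $\nu[\omega_1^n] \le 2^{\kappa n}m[\omega_1^n]$ for all large $n$. Let $G$ be a compact set of measure larger than $1-\eps$ on which this holds for all $n \ge n_0$. By \eqref{eq:decay}, the projection of $\nu|_G$ gives mass at most $2^{-\kappa n}$ to the $\gamma'\lambda_0^n$-neighbourhood of any sphere, for large $n$. Let $E$ be the set where this projection has density at least $1/2$ with respect to $\pi\nu$. Then $\pi\nu(E) \ge 1-2\eps$, and (N1) follows. The same argument for the words $\omega_{1-n}^0$ gives (N2). \qed

\medskip

We close the section by showing that (N1) is needed. For systems with a common fixed point in the line, see Solomyak \cite{Solomyak}.

\begin{example} \label{ex:fixed}
  Let $e \in \R^d$ be a unit vector and $\Omega$ the open unit ball. The maps
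  \begin{equation*}
    \fii_1(x) = \iota(4\iota(x)) \quad\text{and}\quad \fii_2(x) = \iota(4\iota(x)+e)
  \end{equation*}
  form a M\"obius system on $\Omega$, and both fix the origin. The dual maps are $a \mapsto a/4$ and $a \mapsto (a-e)/4$. Hence there are no exact overlaps, and the uniform Bernoulli measure $\nu$ satisfies (N2). Nevertheless, $\dim(\pi\nu) = 0$, while $h_\Phi(\nu)/\chi(\nu) = 1/2$.
\end{example}

\section{Proof of Theorem \ref{thm:Lq}} \label{sec:Lq}

Let $\Lambda_M$ be the set of words $\iii$ with $\ell(\iii) \ge M$ that have no proper prefix with this property. Then $\pi m = \sum_{\iii \in \Lambda_M} p_\iii\fii_\iii\pi m$, and each $\fii_\iii(F)$ has diameter $O(2^{-M})$. It follows that $\sum_{D \in \DD_M} \pi m(D)^q$ is at least a constant times $\sum_{\iii \in \Lambda_M} p_\iii^q$. The latter sum is comparable to $2^{-T(q)M}$, because there is a Gibbs measure giving $[\iii]$ mass comparable to $p_\iii^qr_\iii^{-T(q)}$. Together with H\"older's inequality, this shows that $\tau(q) \le \min\{d(q-1),T(q)\}$.

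For the lower bound, group the words of $\Lambda_M$ by their length and by the value of $Q$. There are $O(M)$ lengths. So there is $n = n(M) \approx M$ such that $\sum_{D \in \DD_M} \pi m(D)^q \le O_q(M^q)S_M$, where
\begin{equation*}
  S_M = \sum_{Q} \biggl( \sum_{\iii \in \Lambda_M \cap \Sigma_n,\ Q(\iii)=Q} p_\iii \biggr)^q.
\end{equation*}
Choose a value $Q$ with probability proportional to its term in this sum. Then choose a word $W$ in that class with probability proportional to $p_W$. A direct calculation gives
\begin{equation} \label{eq:variational}
  \log S_M = H(W)+(q-1)H(W \,|\, Q(W))+q\,\E\log p_W.
\end{equation}
Extend $W$ arbitrarily to an element of $\Sigma$, and let $\nu_M$ be the average of the laws of its first $n$ shifts. Pass to a subsequence of $M$ which realises $\tau(q)$ and along which $\nu_M$ converges to an invariant measure $\bar\nu$. Then $M/n \to \int \chi$ and $\frac1n\E\log p_W \to \int \log p_{\omega_1}\,\mathrm{d}\bar\nu$. Here and below, $\int$ without a measure denotes the average over the ergodic components of $\bar\nu$.

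Fix $l$ and cut $W$ into blocks of length $l$. Given $Q(W)$ and the letters preceding a block, there are $O(l)$ possibilities for the value of $Q$ at that block. We apply the chain rule, average over the $l$ ways of cutting, and use the concavity of conditional entropy. This gives
\begin{equation*}
  H(W) \le \frac nl H_{\nu_M}(\omega_1^l)+O(l), \qquad H(W \,|\, Q(W)) \le \frac nl\bigl(H_{\nu_M}(\omega_1^l \,|\, Q_l)+O(\log l)\bigr)+O(l).
\end{equation*}
By concavity and \eqref{eq:Q}, $\liminf_{l\to\infty} \frac1l H_{\bar\nu}(Q_l) \ge \int \chi(\nu)\dim(\pi\nu)$. Insert these bounds into \eqref{eq:variational}, and let first $M$ and then $l$ tend to infinity. Since $h(\nu \,|\, m) = -h(\nu)-\int \log p_{\omega_1}\,\mathrm{d}\nu$, we arrive at
\begin{equation*}
  \tau(q)\int \chi(\nu) \ge \int \bigl(qh(\nu \,|\, m)+(q-1)\chi(\nu)\dim(\pi\nu)\bigr).
\end{equation*}
Hence some ergodic measure $\nu$ satisfies
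\begin{equation} \label{eq:component}
  \tau(q)\chi(\nu) \ge qh(\nu \,|\, m)+(q-1)\chi(\nu)\dim(\pi\nu).
\end{equation}

Let $\kappa$ be as in Proposition \ref{thm:open}, and set $q_0 = 1+\kappa/(d\chi_{\max})$. If $h(\nu \,|\, m) \ge \kappa$, then \eqref{eq:component} gives $\tau(q) \ge \kappa/\chi_{\max} \ge d(q-1)$ for $1<q \le q_0$. Otherwise $\nu$ is non-degenerate, and Theorem \ref{thm:main} leaves two cases. If $\dim(\pi\nu) = d$, then again $\tau(q) \ge d(q-1)$. If $\chi(\nu)\dim(\pi\nu) = h(\nu)$, then \eqref{eq:component} and the variational principle give
\begin{equation*}
  \tau(q)\chi(\nu) \ge -q\int \log p_{\omega_1}\,\mathrm{d}\nu-h(\nu) \ge T(q)\chi(\nu).
\end{equation*}
In every case, $\tau(q) \ge \min\{d(q-1),T(q)\}$. \qed

\begin{thebibliography}{99}

\bibitem{AKT}
J.~Angelevska, A.~K\"aenm\"aki, and S.~Troscheit.
Self-conformal sets with positive Hausdorff measure.
\emph{Bull. Lond. Math. Soc.}, 52, 2020. arXiv:1803.09113.

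\bibitem{Baker}
S.~Baker.
Iterated function systems with super-exponentially close cylinders.
\emph{Adv. Math.}, 379, 2021.

\bibitem{BK}
B.~B\'ar\'any and A.~K\"aenm\"aki.
Super-exponential condensation without exact overlaps.
\emph{Adv. Math.}, 379, 2021.

\bibitem{BKT}
B.~B\'ar\'any, I.~Kolossv\'ary, and S.~Troscheit.
On exponential separation of analytic self-conformal sets on the real line.
Preprint, 2025.

\bibitem{BSS}
B.~B\'ar\'any, K.~Simon, and A.~\'Spiewak.
Universal projection theorems with applications to multifractal analysis and the dimension of every ergodic measure on self-conformal sets simultaneously.
arXiv:2412.03529.

\bibitem{Bowen}
R.~Bowen.
\emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}.
Lecture Notes in Mathematics 470, Springer, 1975.

\bibitem{FH}
D.-J.~Feng and H.~Hu.
Dimension theory of iterated function systems.
\emph{Comm. Pure Appl. Math.}, 62:1435--1500, 2009.

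\bibitem{FR}
Z.~Feng and A.~Rapaport.
Dimension of self-conformal measures associated to an exponentially separated holomorphic IFS.
arXiv:2608.17137.

\bibitem{Hochman2014}
M.~Hochman.
On self-similar sets with overlaps and inverse theorems for entropy.
\emph{Ann. of Math. (2)}, 180:773--822, 2014.

\bibitem{HochmanRd}
M.~Hochman.
On self-similar sets with overlaps and inverse theorems for entropy in $\R^d$.
\emph{Mem. Amer. Math. Soc.}; arXiv:1503.09043.

\bibitem{HS}
M.~Hochman and B.~Solomyak.
On the dimension of Furstenberg measure for $SL_2(\R)$ random matrix products.
\emph{Invent. Math.}, 210:815--875, 2017.

\bibitem{JR}
T.~Jordan and A.~Rapaport.
Dimension of ergodic measures projected onto self-similar sets with overlaps.
arXiv:1908.00271.

\bibitem{KK}
S.~Kittle and C.~Kogler.
The exact overlaps conjecture for self-similar measures on the real line.
arXiv:2610.10511.

\bibitem{KLW}
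D.~Kleinbock, E.~Lindenstrauss, and B.~Weiss.
On fractal measures and Diophantine approximation.
\emph{Selecta Math.}, 10:479--523, 2004.

\bibitem{OpenAI}
OpenAI.
The entropy-rate dimension formula for self-similar measures on the line.
Preprint, github.com/openai/math, result 148, 2026.

\bibitem{Rapaport}
A.~Rapaport.
Dimension of self-conformal measures associated to an exponentially separated analytic IFS on $\R$.
arXiv:2412.16753.

\bibitem{RR}
A.~Rapaport and H.~Ren.
Dimension of Furstenberg measures on $\mathbb{CP}^1$.
Preprint, 2025.

\bibitem{Shmerkin}
P.~Shmerkin.
On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions.
\emph{Ann. of Math. (2)}, 189:319--391, 2019.

\bibitem{Solomyak}
B.~Solomyak.
On nonlinear iterated function systems with overlaps.
arXiv:2401.03535.

\bibitem{ST}
B.~Solomyak and Y.~Takahashi.
Diophantine property of matrices and attractors of projective iterated function systems in $\mathbb{RP}^1$.
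\emph{Int. Math. Res. Not. IMRN}, 2021.

\bibitem{Sullivan}
D.~Sullivan.
Differentiable structures on fractal-like sets, determined by intrinsic scaling functions on dual Cantor sets.
\emph{Proc. Sympos. Pure Math.}, 48:15--23, 1988.

\bibitem{Tao}
T.~Tao.
Sumset and inverse sumset theory for Shannon entropy.
\emph{Combin. Probab. Comput.}, 19:603--639, 2010.

\bibitem{Usuki}
S.~Usuki.
On the $L^q$ dimension of stationary measures for M\"obius iterated function systems.
Preprint, 2025.

\end{thebibliography}

\end{document}
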